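\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}
\title[Filling of pseudoconvex CR submanifolds]{On the filling of
pseudoconvex CR submanifolds of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact strictly pseudoconvex CR manifold of dimension three
which is embedded in a complex projective space, or in any compact K\"ahler
manifold, bounds a complex surface there. It therefore embeds in an affine
space. More generally, we solve the complex Plateau problem in a compact
K\"ahler manifold for connected pseudoconvex boundaries which either contain
no complex hypersurface, or are real analytic and not Levi flat.
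\end{abstract}

\maketitle
\tableofcontents

\section{Statement of the main results}

Let $(N,\omega)$ be a compact K\"ahler manifold of dimension $n$, with complex
structure $J$, and let $M$ be a compact connected smooth real submanifold of
$N$ of dimension $2p-1\geq 3$. The complex Plateau problem is to decide whether
$M$ is the boundary of a $p$-dimensional analytic subset of $N\setminus M$. For
this, $M$ must be orientable and \emph{maximally complex}, which means that
$HM=TM\cap JTM$ has complex rank $p-1$ at every point.

Harvey and Lawson showed that these conditions are sufficient in $\C^n$
\cite{HL75}, and in $\CP_n$ if $M$ misses a linear subspace of codimension less
than $p$ \cite{HL77}. They are not sufficient in $\CP_n$ in general. Dolbeault
and Henkin \cite{DH} found a necessary and sufficient condition: some Cauchy
integrals over the linear sections of $M$ must be, up to affine terms, finite
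signed sums of solutions of the shock wave equation. Refinements and other
criteria are given in \cite{Di,HL04,HL09}. All these conditions are global, and
they leave open whether a condition on the Levi form of $M$ is enough.
\medskip

The main case is that of a strictly pseudoconvex $M$ of dimension three. In
dimension at least five, a compact strictly pseudoconvex CR manifold always
embeds in an affine space \cite{Bo}, and so it has an abstract filling. In
dimension three this fails for the example of Rossi \cite{Ro}, and even for
generic perturbations of the standard sphere \cite{BE}. Can such a manifold be
embedded in a projective space? The closest results that we know are due to
Sarkis. He proved that Rossi's example does not embed in $\CP_n$ \cite{Sa99}.
He also proved that a compact strictly pseudoconvex CR manifold embedded in a
disk-convex K\"ahler manifold embeds in an affine space \emph{provided that it
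carries a non constant CR function} \cite{Sa02}. An embedding in $\CP_n$
supplies only meromorphic functions, and to our knowledge the general question
has remained open. Theorem~\ref{T2} below answers it.
\medskip

We call a maximally complex $M$ \emph{pseudoconvex} if there is a real
$1$-form $\theta$ on $M$, with kernel $HM$ at every point, whose Levi form
\[
HM\ni v\longmapsto d\theta(v,Jv)
\]
is non negative. We then orient $M$ by $\theta\wedge\omega^{p-1}$. We call $M$
\emph{Levi flat} if the Levi form vanishes identically, and \emph{minimal} if
$M$ contains no germ of complex manifold of dimension $p-1$. We set
$d^c=i(\overline\partial-\partial)$. The notation $d[V]=[M]$ means that
$\int_Vd\beta=\int_M\beta$ for every smooth $(2p-1)$-form $\beta$ on $N$.
\medskip

\noindent\textbf{Main hypothesis.} $M$ is maximally complex and pseudoconvex.
Moreover, either $M$ is minimal, or $M$ is real analytic and not Levi flat.
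\medskip

This covers all strictly pseudoconvex $M$, and all pseudoconvex $M$ of finite
type.

\begin{theorem}\label{T1}
Under the main hypothesis, the following hold.

\textbf{A.} There is an irreducible $p$-dimensional analytic subset $V$ of
$N\setminus M$, of finite volume, such that $d[V]=[M]$.

\textbf{B.} There are a compact connected normal complex space $Z$ with smooth
pseudoconvex boundary $M$, and a map $F:Z\to N$ with the following properties.
It is holomorphic in the interior of $Z$, it is a smooth embedding near $M$ and
the identity on $M$, and over $N\setminus M$ it is the normalization of $V$.
\end{theorem}

\noindent\textbf{Remarks. 1.} Let $\gamma$ be a non separating real analytic
simple closed curve in an elliptic curve $C$. The hypersurface
$\gamma\times\CP_{p-1}$ of $C\times\CP_{p-1}$ is Levi flat and is not
homologous to zero. It has small real analytic deformations which are not Levi
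flat, and these do not bound either. So one cannot allow Levi flat $M$, and one
cannot drop pseudoconvexity.

\textbf{2.} The K\"ahler assumption is needed. The image of the unit sphere in
the Hopf manifold $(\C^p\setminus\{0\})/(z\sim 2z)$ is strictly pseudoconvex
and is not homologous to zero.

\textbf{3.} The proof applies to every pseudoconvex $M$ which is not Levi flat
and has a complex collar in the sense of lemma~\ref{collar}. Minimality and
real analyticity are two ways to obtain this collar. We do not treat the
remaining smooth $M$, which contain complex hypersurfaces.

\begin{theorem}\label{T2}
For a compact connected smooth strictly pseudoconvex CR manifold $M$ of
dimension three, the following are equivalent.
\begin{enumerate}
\item $M$ has a CR embedding in a compact K\"ahler manifold.
\item $M$ has a CR embedding in some $\CP_n$.
\item $M$ has a CR embedding in some $\C^n$.
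\item $M$ is the pseudoconvex boundary of a compact complex surface.
\end{enumerate}
\end{theorem}

\noindent\textbf{Remarks. 1.} In particular, $M$ is fillable as soon as the
quotients of finitely many CR sections of some CR line bundle embed it in a
projective space.

\textbf{2.} Rossi's example is a double cover of a real hypersurface of an
affine quadric. It is thus CR immersed in $\C^3$, and it is embedded in a non
compact K\"ahler surface. So embeddings cannot be replaced by immersions, and
compactness cannot be dropped from (1).
\medskip

In a related problem, Henkin and Michel \cite{HM} recover a bordered
Riemann surface from finitely many Cauchy data. They embed the boundary in
$\CP_2$ by quotients of holomorphic forms. They then obtain a concrete complex
curve as the analytic continuation of a union of graphs, and the abstract
surface as a normalization of this curve (see their theorem~3a and the fourth
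remark after it). For boundaries of dimension one, the existence of a
\emph{finite} family of graphs is a hypothesis, namely the shock wave condition
of \cite{DH}.

Our scheme is similar, but in higher dimension, where finiteness can be proved.
We start from the graphs attached to $M$ by local extension of CR functions,
and we continue them as far as they go. This takes place in the complex
manifold $\cX$ of all germs of $p$-dimensional complex submanifolds of $N$,
which is described in section~\ref{S2}. Let $G$ be the Grassmann bundle of
complex $p$-planes tangent to $N$. It is a compact K\"ahler manifold, and we
fix a K\"ahler form $\omega_G$ on it which dominates the pullback of $\omega$.
Let $g:\cX\to G$ send a germ to its tangent plane, and set
$\omega_0=g^*\omega_G$.

\begin{theorem}\label{T3}
There is a constant $A\geq 1$ with the following property. For every connected
component $\cX_0$ of $\cX$ and every compact subset $K$ of $\cX_0$, there is a
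complete K\"ahler form $\widehat\omega\geq\omega_0$ on $\cX_0$ which equals
$A\omega_0$ near $K$.
\end{theorem}

The next result replaces the shock wave condition. It has no analogue for
$p=1$.

\begin{theorem}\label{T4}
Let $Y$ be a connected K\"ahler manifold of dimension $p\geq2$ with compact
connected boundary, the complex structure and the metric being smooth up to the
boundary. Assume that $Y$ is complete as a metric space, and that the trace of
the Levi form of the boundary is non negative and not identically zero. Then
the volume of $Y$ is finite. It is bounded by a constant which depends only on
the K\"ahler structure of a collar of the boundary.
\end{theorem}

Section~\ref{S2} contains the local constructions. Theorems~\ref{T3}
and~\ref{T4} are proved in sections~\ref{S3} and~\ref{S4}, and
theorems~\ref{T1} and~\ref{T2} are deduced from them in section~\ref{S5}. The
way a complete metric is obtained from a quasi-plurisubharmonic function in
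section~\ref{S3} is borrowed from Demailly \cite{De82}. The integration by
parts of section~\ref{S4} is the one which shows that harmonic functions of
finite energy on a complete K\"ahler manifold are pluriharmonic; see Gromov
\cite{Gr} and Napier and Ramachandran \cite{NR}. Complete K\"ahler metrics were
used to fill hyperconcave ends, in dimension two also, by Marinescu and Dinh
\cite{MD}. No such information on the ends is available here.

\section{Collars and spaces of germs}\label{S2}

\begin{lemma}\label{collar}
Under the main hypothesis, $M$ is not Levi flat and has a complex collar. This
means a smooth embedding $c:M\times[0,1]\to N$ with $c(x,0)=x$, whose image has
complex tangent spaces, and such that $-d^ct$ restricts on $M$ to a positive
multiple of $\theta$. Here $t$ is the coordinate of $[0,1]$.
\end{lemma}

\begin{proof}
A Levi flat $M$ is foliated by complex manifolds of dimension $p-1$, so it is
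not minimal. This gives the first claim.

For $x\in M$, the space $E_x=T_xM+JT_xM$ has complex dimension $p$. Choose
holomorphic coordinates $(z,w)\in\C^p\times\C^{n-p}$ centered at $x$ with
$E_x=\{dw=0\}$. Near $x$, $M$ is the graph of a smooth CR map $f$ over a real
hypersurface $M'=\{\rho=0\}$ of $\C^p$. We choose the sign of $\rho$ so that
$d^c\rho$ induces a positive multiple of $\theta$. Then the side $\{\rho<0\}$
is pseudoconvex along $M'$.

Near $0$, the map $f$ extends holomorphically to this side, smoothly up to
$M'$. If $M$ is real analytic, this holds because real analytic CR functions
extend to a full neighborhood. If $M$ is minimal, we use Tr\'epreau's theorem
\cite{Tr}: when $M'$ contains no germ of complex hypersurface at $0$, one of
its two sides has the property that functions holomorphic on it near $0$ extend
across $0$. This side is not the pseudoconvex one, so it is $\{\rho>0\}$. Now
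$f$ is locally the difference of the boundary values of two maps which are
holomorphic on the two sides and smooth up to $M'$ \cite{AH}. The one defined
on $\{\rho>0\}$ extends across $0$, and the assertion follows.

The graph of the extension is a complex manifold with boundary a neighborhood
of $x$ in $M$. At each boundary point, its tangent half-space is the half of
$E$ singled out by $\theta$. Two such manifolds are therefore, near a common
boundary point, graphs over the same side in the same coordinates. They have
the same boundary values, so they coincide near that point.

Choose a smooth submanifold $X\simeq M\times(-1,1)$ of $N$ which contains
$M=M\times\{0\}$ and is tangent to $E$ along $M$, the positive side
corresponding to these half-spaces. Choose a tubular neighborhood of $X$. Near
their boundaries, our local graphs are smooth sections of it over open subsets
of $M\times[0,1)$, and their germs agree along $M$. As $M$ is compact, they
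glue to a section over $M\times[0,\varepsilon]$ for some $\varepsilon>0$.
Rescaling $t$ gives $c$.
\end{proof}

Let $\cZ$ be the set of all irreducible germs of $p$-dimensional analytic sets
at points of $N$, and let $\iota:\cZ\to N$ send a germ to its base point. If
$B$ is an analytic subset of pure dimension $p$ of an open subset of $N$, the
points of its normalization $\widetilde B$ are the irreducible components of
the germs of $B$. Thus $\widetilde B\subset\cZ$. A small neighborhood of a germ
$\xi$ in $\widetilde B$ is the normalization of a representative of $\xi$, so
it does not depend on $B$. Hence the sets $\widetilde B$, declared open, make
$\cZ$ a normal complex space on which $\iota$ is holomorphic. This space is
Hausdorff, because two distinct germs at the same point are distinct points of
the normalization of the union of two representatives.

The smooth germs form an open subset $\cX$ of $\cZ$. It is a complex manifold,
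$\iota$ is an immersion on it, and $g$ is holomorphic. Thus
$\omega_0\geq\iota^*\omega$ is a K\"ahler form, and in particular the
components of $\cX$ are second countable. Every locally closed $p$-dimensional
complex submanifold of $N$ is identified with an open subset of $\cX$. The
complement of $\cX$ in the normal space $\cZ$ is locally contained in a nowhere
dense analytic set. Therefore
\begin{equation}\label{conn}
O\cap\cX\text{ is connected and dense in }O
\quad\text{for every connected open }O\subset\cZ .
\end{equation}

\section{Complete metrics, proof of theorem~\ref{T3}}\label{S3}

Let $a$ be a point of $G$, that is, a $p$-plane tangent to $N$ at some point.
Choose holomorphic coordinates $(z_a,w_a)\in\C^p\times\C^{n-p}$ centered at
that point, whose range contains $\{|z_a|\leq3,\ |w_a|\leq3\}$, and in which
the plane is $\{dw_a=0\}$. Writing planes as $\{dw_a=q_a\,dz_a\}$ gives a chart
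$(z_a,w_a,q_a)$ of $G$. With Euclidean norms, set
\[
U_a(s)=\{|z_a|<s,\ |w_a|<s,\ |q_a|<s\},\qquad 0<s\leq3 .
\]
We fix a finite set of points $a$ such that the $U_a(1)$ cover $G$.

The map $z_a$ is a local biholomorphism from $S_a=g^{-1}(U_a(3))$ to $\C^p$.
For $\xi\in S_a$, let $\delta_a(\xi)$ be the radius of the largest open ball
centered at $z_a(\xi)$ over which this map has a holomorphic section through
$\xi$. In other words, $\xi$ is the germ of a graph $w_a=h(z_a)$, and
$\delta_a(\xi)$ is the radius of the largest ball to which $h$ extends with
$(z,h(z),h'(z))\in U_a(3)$. The function $\delta_a$ is continuous, with values
in $(0,3]$.

\begin{lemma}\label{psh}
The function $-\log\delta_a$ is plurisubharmonic on $S_a$.
\end{lemma}

\begin{proof}
Consider the \'etale space of germs $h$ of holomorphic maps from $\C^p$ to
$\C^{n-p}$. Each of its components is the domain of existence of a holomorphic
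map. It is thus an unramified domain of holomorphy over $\C^p$, and it is Stein
by Oka's theorem. The manifold $S_a$ is the open subset of this space on which
the three holomorphic maps $z$, $h(z)$ and $h'(z)$ have norm less than $3$. So
the components of $S_a$ are Stein too. On a Stein Riemann domain, minus the
logarithm of the boundary distance is plurisubharmonic. For these classical
facts, see \cite[section 5.4]{Ho}.
\end{proof}

The bound on $h'$ in the definition of $S_a$ makes $\delta_a$ essentially
independent of the chart.

\begin{lemma}\label{compare}
There is $C_0\geq1$ such that $\delta_a(\xi)\leq C_0\,\delta_b(\xi)$ for all
$a$, $b$ and all $\xi\in\cX$ with
$g(\xi)\in\overline{U_a(2)}\cap\overline{U_b(2)}$.
\end{lemma}

\begin{proof}
Fix a compact neighborhood $L$ of $\overline{U_a(2)}\cap\overline{U_b(2)}$ in
$U_a(3)\cap U_b(3)$. For a plane $P\in L$, the linear map
$\ell(P)=dz_b\circ(dz_a|_P)^{-1}$ of $\C^p$ is invertible. It is uniformly
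continuous in $P$, and its inverse is bounded on $L$.

Set $r=\delta_a(\xi)$ and $z_0=z_a(\xi)$, and let $h$ be the corresponding map
on the ball $B(z_0,r)$. The holomorphic map $j(z)=(z,h(z),h'(z))$ takes its
values in $U_a(3)$. Cauchy's inequalities give
\[
|j(z)-j(z_0)|\leq C\,|z-z_0|/r\qquad\text{for }|z-z_0|\leq r/2,
\]
with $C$ independent of $\xi$. So there is $\varepsilon>0$, independent of
$\xi$, such that on $B(z_0,\varepsilon r)$ we have $j(z)\in L$ and
\[
\big\|\ell(j(z_0))^{-1}\ell(j(z))-\mathrm{Id}\big\|\leq\tfrac12 .
\]
The map $\Phi(z)=z_b(z,h(z))$ has differential $\ell(j(z))$. It is therefore
injective on $B(z_0,\varepsilon r)$, and its image contains the ball of radius
$\varepsilon'r$ centered at $\Phi(z_0)$, with $\varepsilon'>0$ independent of
$\xi$. Composing $\Phi^{-1}$ with the section defined by $h$, we get a section
of $z_b:S_b\to\C^p$ over this ball. Thus $\delta_b(\xi)\geq\varepsilon'r$.
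There are finitely many pairs $(a,b)$, and the lemma follows.
\end{proof}

\subsection{Proof of theorem~\ref{T3}}
Choose smooth functions $\tau_a$ on $G$ which vanish on $U_a(1)$ and equal
$-1-\log C_0$ on a neighborhood of $G\setminus U_a(2)$. For $\xi\in\cX_0$ set
\[
\varphi_0(\xi)=\max\big\{-\log\delta_a(\xi)+\tau_a(g(\xi))\ ;\
g(\xi)\in U_a(2)\big\}.
\]
If $g(\xi)\in U_a(2)$ is close to the boundary of $U_a(2)$, the term of index
$a$ is smaller than that of any index $b$ with $g(\xi)\in U_b(1)$, by
lemma~\ref{compare}. So $\varphi_0$ is locally the maximum of a fixed finite
family of these terms. It is therefore continuous. By lemma~\ref{psh},
$dd^c\varphi_0\geq-C_1\omega_0$, where $C_1\geq0$ is such that
$dd^c\tau_a\geq-C_1\omega_G$ for all $a$.

By Richberg's theorem \cite{Ri,De92}, a continuous quasi-plurisubharmonic
function can be approximated uniformly by smooth ones, with an arbitrarily
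small loss in the lower bound for $dd^c$. So there is a smooth function
$\varphi\geq\varphi_0$ on $\cX_0$ with $dd^c\varphi\geq-(C_1+1)\omega_0$. It
satisfies
\begin{equation}\label{lower}
\varphi\geq-\log\delta_a\qquad\text{on }\cX_0\cap g^{-1}(U_a(1)).
\end{equation}

Take $s_0>\max(1,\sup_K\varphi)$. Let $\chi$ be a smooth convex function which
vanishes on $(-\infty,s_0]$ and satisfies $0\leq\chi'\leq1$, and
$\chi''(s)=s^{-2}$ for large $s$. With $A=C_1+2$, we have
\[
\widehat\omega:=A\omega_0+dd^c\chi(\varphi)\ \geq\
\omega_0+\chi''(\varphi)\,d\varphi\wedge d^c\varphi .
\]
This is a K\"ahler form, and it equals $A\omega_0$ near $K$.

To prove completeness, it is enough to show that every path
$\sigma:[0,1)\to\cX_0$ of finite $\widehat\omega$-length has a limit in
$\cX_0$. Since $\int^\infty\sqrt{\chi''(s)}\,ds=\infty$, the function $\varphi$
is bounded above along $\sigma$. The path $g\circ\sigma$ has finite length in
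the compact manifold $G$, so it converges to a point of some $U_a(1)$. By
\eqref{lower}, there is $r>0$ such that $\sigma(s)\in S_a$ and
$\delta_a(\sigma(s))\geq r$ for $s$ close to $1$. Choose such an $s_1$ for
which, in addition, $z_a(\sigma(s))$ stays within distance $r/2$ of
$z_a(\sigma(s_1))$ for all $s\geq s_1$. By uniqueness of lifts, $\sigma$ is
given on $[s_1,1)$ by applying to $z_a\circ\sigma$ the section through
$\sigma(s_1)$, which is defined on a ball of radius $r$. As $z_a\circ\sigma$
converges in this ball, $\sigma$ converges.\qed

\section{Finiteness of the volume, proof of theorem~\ref{T4}}\label{S4}

In this section $M$ denotes the boundary of $Y$ and $\omega$ the K\"ahler form
of $Y$. Let $\nu$ be the exterior unit normal. Let $\rho$ be a defining
function of $M$, negative inside, with $|d\rho|=1$ on $M$. The trace $H$ of the
Levi form is given by
\begin{equation}\label{trace}
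\big(d^c\rho\wedge dd^c\rho\wedge\omega^{p-2}\big)\big|_M=(p-2)!\,H\,dS ,
\end{equation}
where $dS$ is the volume form of $M$ oriented as a boundary. Fix a collar
$W\simeq M\times[0,1]$ of $M=M\times\{0\}$ in $Y$. The letter $C$ denotes
positive constants which depend only on $W$ and its K\"ahler structure.

For $0<\lambda\leq1$, let $u=u_\lambda$ minimize
$\int_Y(|du|^2+\lambda u^2)$ among the real functions of the Sobolev space
$H^1(Y)$ with trace $1$ on $M$, and let $E$ be the minimum. Truncation gives
$0\leq u\leq1$. The function $u$ is smooth up to $M$ and satisfies
$\Delta u=\lambda u$. Set $\kappa=\partial u/\partial\nu\geq0$ on $M$. Let
$\zeta$ be a smooth function with compact support, equal to $1$ near $M$.
Testing the Euler equation with $u-\zeta$ and applying Green's formula, we get
\begin{equation}\label{energy}
E=\int_Y\big(\langle du,d\zeta\rangle+\lambda u\zeta\big)=\int_M\kappa\,dS .
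\end{equation}
Our aim is to show that $E\leq C\lambda$.

\begin{lemma}\label{stokes}
We have $\int_M\kappa^2H\,dS\leq\lambda E$.
\end{lemma}

\begin{proof}
As $u$ is constant on $M$, the restriction of $d^cu$ to $M$ is
$\kappa\,d^c\rho$. That of $dd^cu$ is therefore
$d\kappa\wedge d^c\rho+\kappa\,dd^c\rho$. By \eqref{trace},
\[
\big(d^cu\wedge dd^cu\wedge\omega^{p-2}\big)\big|_M=(p-2)!\,\kappa^2H\,dS .
\]
Let $\mu_1,\dots,\mu_p$ be the eigenvalues of $dd^cu$ with respect to $\omega$.
Their sum is $\Delta u$. Writing $|dd^cu|^2=\sum\mu_j^2$, we have
\[
(dd^cu)^2\wedge\omega^{p-2}
=(p-2)!\,\big((\Delta u)^2-|dd^cu|^2\big)\,\frac{\omega^p}{p!}.
\]

Since $Y$ is complete and $M$ is compact, the distance to $M$ is a proper
function. It provides compactly supported Lipschitz functions
$0\leq\zeta_k\leq1$ which equal $1$ near $M$, increase to $1$, and satisfy
$|d\zeta_k|\leq1/k$. We apply Stokes' formula to
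$\zeta_k^2\,d^cu\wedge dd^cu\wedge\omega^{p-2}$. As $d\omega=0$, this gives
\begin{align*}
\int_M\kappa^2H\,dS
&\leq\int_Y\zeta_k^2\big((\Delta u)^2-|dd^cu|^2\big)
 +C\int_Y\zeta_k\,|d\zeta_k|\,|du|\,|dd^cu|\\
&\leq\int_Y(\Delta u)^2+\frac{C^2}{4k^2}\int_Y|du|^2 .
\end{align*}
The last term tends to $0$ as $k\to\infty$, and
$\int_Y(\Delta u)^2=\lambda^2\int_Yu^2\leq\lambda E$.
\end{proof}

\begin{lemma}\label{harnack}
There is a number $m=m_\lambda\geq0$ such that
$C^{-1}m\leq\kappa\leq C(m+\lambda)$ on $M$.
\end{lemma}

\begin{proof}
The function $v=1-u$ is non negative, vanishes on $M$, and satisfies
$0\leq-\Delta v\leq\lambda$. Let $h\geq0$ be the harmonic function on $W$ which
equals $v$ on the boundary of $W$. Let $b$ solve $-\Delta b=1$ on $W$ with zero
boundary values. By the maximum principle, $h\leq v\leq h+\lambda b$.

Let $m$ be the value of $h$ at a fixed point of $M\times\{1/2\}$. As $M$ is
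connected, Harnack's inequality gives $C^{-1}m\leq h\leq Cm$ on
$M\times\{1/2\}$. Let $h_0$ be the harmonic function on $M\times[0,1/2]$ which
equals $0$ on $M$ and $1$ on $M\times\{1/2\}$. The maximum principle yields
\[
C^{-1}m\,h_0\leq v\leq Cm\,h_0+\lambda b\qquad\text{on }M\times[0,1/2].
\]
All three members vanish on $M$, so their interior normal derivatives satisfy
the same inequalities. That of $v$ is $\kappa$, and that of $h_0$ is positive
by Hopf's lemma. The lemma follows.
\end{proof}

\subsection{Proof of theorem~\ref{T4}}
By \eqref{energy} and lemma~\ref{harnack}, $E\leq C(m+\lambda)$. Since $H\geq0$
and $\int_MH\,dS>0$, the two lemmas give
\[
m^2\leq C\lambda E\leq C'\lambda(m+\lambda).
\]
Hence $m\leq C\lambda$, and so $E\leq C\lambda$. This implies
\[
\int_Y|du_\lambda|^2\leq C\lambda\qquad\text{and}\qquad
\int_Yu_\lambda^2\leq C .
\]
As $Y$ is connected and $u_\lambda=1$ on $M$, the first bound and Poincar\'e's
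inequality show that $u_\lambda\to1$ in $L^2$ on every compact subset of $Y$
when $\lambda\to0$. By the second bound, every compact subset of $Y$ has volume
at most $C$.\qed

\section{Existence and normalization, proofs of theorems~\ref{T1}
and~\ref{T2}}\label{S5}

Let $c$ be the collar given by lemma~\ref{collar}. Because $c$ is an embedding,
$c(M\times(0,1))$ is a locally closed complex submanifold of $N$. We identify
it with an open subset of a component $\cX_0$ of $\cX$. Then
$\Sigma=c(M\times\{1/2\})$ is a compact connected two-sided real hypersurface
of $\cX_0$. We call $\{t>1/2\}$ its inner side and $\{t<1/2\}$ its outer side.
Let $\widehat\omega$ be given by theorem~\ref{T3} with $K=\Sigma$.

We define a connected manifold $Y'$ with boundary $\Sigma$. If
$\cX_0\setminus\Sigma$ is disconnected, it has two components, and $Y'$ is the
closure in $\cX_0$ of the one on the inner side. Otherwise $\Sigma$ is a slit,
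in the terminology of \cite{HM}. Cutting $\cX_0$ along $\Sigma$ then gives a
connected manifold $P$ with two boundary components, one adjacent to the inner
side and one adjacent to the outer side. We take copies $P_0,P_1,\dots$ of $P$
and glue the outer boundary of $P_k$ to the inner boundary of $P_{k+1}$. The
result is $Y'$; it is one half of an infinite cyclic covering of $\cX_0$. In
both cases $\widehat\omega$ induces a complete K\"ahler metric on $Y'$.

Let $Y$ be obtained by gluing $c(M\times[0,1/2])$ to $Y'$ along $\Sigma$. It is
a connected complex manifold with boundary $M$. By lemma~\ref{collar}, the Levi
form of this boundary is non negative and not identically zero, and the
boundary orientation is the given one. The inclusion of the collar and the map
$\iota$ define an immersion $F:Y\to N$, holomorphic in the interior. The
tangent plane of the collar varies smoothly up to $M$. So $A\omega_0$ is a
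K\"ahler form on $c(M\times[0,1/2])$, smooth up to $M$, and it agrees with
$\widehat\omega$ near $\Sigma$. We thus get a complete K\"ahler form on $Y$
which dominates $F^*\omega$.

\begin{lemma}\label{finite}
The manifold $Y$ has finite volume for this form. The hypersurface $\Sigma$
separates $\cX_0$, and the interior of $Y$ is an open subset of $\cX_0$.
\end{lemma}

\begin{proof}
The first claim follows from theorem~\ref{T4}. If $\Sigma$ were a slit, $Y$
would contain infinitely many copies of $P$, and its volume would be infinite.
So $\Sigma$ separates. The connected set $c(M\times(0,1/2))$ lies in the outer
component of $\cX_0\setminus\Sigma$, hence it is disjoint from $Y'$. This gives
the last claim.
\end{proof}

\begin{lemma}\label{thin}
The manifold $Y\setminus F^{-1}(M)$ is connected.
\end{lemma}

\begin{proof}
It is enough to show that the closed set $F^{-1}(M)$ meets the interior of $Y$
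in a set of zero $(2p-1)$-dimensional Hausdorff measure. Suppose that it does
not. Then there is a locally closed complex submanifold $B$ of $N$, all of
whose germs lie in the interior of $Y$, such that $B\cap M$ has positive
measure in $M$. Let $x\in B\cap M$ be a point of density. Then
$T_xM\subset T_xB$, so $T_xB=E_x$.

In the coordinates used for lemma~\ref{collar}, $B$ and the collar are the
graphs of two holomorphic maps. In every neighborhood of $x$, these maps agree
on a subset of positive measure of the boundary $M'$. By the boundary
uniqueness theorem, $B$ contains the collar near $x$. Therefore, as $t\to0$,
the point $c(x,t)$ tends in $\cX$ to the germ of $B$ at $x$, which is an
interior point of $Y$. But in $Y$ it tends to the boundary point $x$. This is a
contradiction.
\end{proof}

\subsection{Proof of part A of theorem~\ref{T1}}
For a smooth $2p$-form $\alpha$ on $N$, set $T(\alpha)=\int_YF^*\alpha$. The
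pullback of a smooth form on $N$ is bounded for the metric of $Y$, so the
integral converges by lemma~\ref{finite}. Let $\zeta_k$ be cut-off functions as
in the proof of lemma~\ref{stokes}. For a smooth $(2p-1)$-form $\beta$ on $N$,
\[
\int_Y\zeta_k\,F^*d\beta=\int_M\beta-\int_Yd\zeta_k\wedge F^*\beta .
\]
The last integral is $O(1/k)$ because the volume is finite. Hence
$T(d\beta)=\int_M\beta$.

The current $T$ is a countable sum, of finite total mass, of currents of
integration on Borel subsets of complex submanifolds. So it is rectifiable,
with integer multiplicities, and it is positive of bidimension $(p,p)$. It has
no mass on $M$, and it is closed in $N\setminus M$. King's theorem \cite{Ki}
states that a closed positive locally rectifiable current of bidimension
$(p,p)$ on a complex manifold is a locally finite sum of currents of
integration on irreducible analytic sets, with positive integer coefficients.
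So the support $V$ of $T$ in $N\setminus M$ is an analytic set of pure
dimension $p$. By positivity, $V$ is the closure of $F(Y)\setminus M$ in
$N\setminus M$.

The connected manifold $Y\setminus F^{-1}(M)$ is mapped into a single
irreducible component of $V$, and its image is dense in $V$. So $V$ is
irreducible. By lemma~\ref{finite}, the preimages of a point $y\in V$ under $F$
are distinct $p$-dimensional smooth germs at $y$, all contained in $V$. If $y$
is a regular point of $V$, there is at most one such germ. The multiplicity of
$T$ is therefore one. So $T=[V]$, the volume of $V$ is finite, and
$d[V]=[M]$.\qed

\subsection{Proof of part B of theorem~\ref{T1}}
The same use of King's theorem, with $Y'$ in place of $Y$, shows that
$F(Y')\setminus F(\Sigma)$ is contained in an analytic subset $V'$ of
$N\setminus F(\Sigma)$ of pure dimension $p$. Let $Z'$ be the closure of $Y'$
in $\cZ$.

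We first check that $Z'$ is compact. The compact sets $M$ and $F(\Sigma)$ are
disjoint. So $N$ is covered by finitely many compact sets $L_i$, each of which
has an open neighborhood $O_i$ missing $M$ or missing $F(\Sigma)$. Set
$B_i=V\cap O_i$ in the first case and $B_i=V'\cap O_i$ otherwise. Every germ in
$Y'$ whose base point lies in $O_i$ belongs to $\widetilde B_i$. Hence $Y'$ is
contained in the union of the sets $\widetilde B_i\cap\iota^{-1}(L_i)$. These
are compact, since a normalization is a proper map.

Next, $Z'\setminus\Sigma$ is open in $\cZ$. Indeed, let $O$ be a connected open
subset of $\cZ$ which meets $Z'$ and misses $\Sigma$. Then $O\cap Y'$ is non
empty, and it is open and closed in $O\cap\cX$. By \eqref{conn}, it equals
$O\cap\cX$ and is dense in $O$. So $O\subset Z'$.

Let $Z$ be obtained by gluing $c(M\times[0,1/2])$ to $Z'$ along $\Sigma$. It is
a compact connected normal complex space with smooth pseudoconvex boundary $M$.
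Its interior is an open subset of $\cZ$, and $\iota$ extends $F$ to $Z$. The
set $Z\setminus F^{-1}(M)$ is a non empty open subset of $\widetilde V$. It is
also closed in $\widetilde V$, because it is proper over $N\setminus M$. Since
$V$ is irreducible, $\widetilde V$ is connected, and the two sets are
equal.\qed

\subsection{Proof of theorem~\ref{T2}}
It is clear that (3) implies (2) and that (2) implies (1).

Assume (1). The image of $M$ is a maximally complex submanifold whose induced
CR structure is the given one. It is strictly pseudoconvex, so it satisfies the
main hypothesis with $p=2$. Theorem~\ref{T1}.B gives a compact normal surface
$Z$ with pseudoconvex boundary $M$. The singular points of $Z$ are interior and
finite in number. Resolving them gives (4).

That (4) implies (3) is a theorem of Kohn \cite{Ko85,Ko86}. On the strictly
pseudoconvex boundary of a compact complex manifold, $\overline\partial_b$ has
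closed range in $L^2$, and a compact strictly pseudoconvex CR manifold with
this property embeds in an affine space.\qed

\end{document}
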